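\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\1}{\mathbf 1}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ud}{\,\mathrm d}

\title[Maximal estimates for arbitrary bases of rectangles]
{Beyond the Zygmund conjecture: maximal estimates for arbitrary bases of rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

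\begin{document}
\begin{abstract}
We prove an endpoint estimate for the maximal operator of every
translation-invariant family of products of $m$ cubes, in terms of the order
structure of its side lengths. Martikainen's weak $L(\log L)^{m-2}$ theorem is a
special case, and its monotonicity hypothesis can be replaced by the absence of
any one permutation pattern. The $L^p$ norm of every such operator is comparable
to $(p')^\kappa$, $1<p\leq2$, for an explicit integer $\kappa$. In contrast, we
find a basis in $\R^3$ whose sharp weak type is $L(\log L)^{\log_36}$, which
disproves a conjecture of Hagelstein and Stokolos. For any number of side lengths
that are nonconstant nondecreasing monomials in $k$ parameters, we obtain the weak
$L(\log L)^{k-1}$ estimate predicted by Zygmund, up to a factor growing more
slowly than every iterated logarithm.
\end{abstract}
\maketitle

\section{Introduction}

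Write $\R^d=\R^{d_1}\times\cdots\times\R^{d_m}$. A \emph{rectangle} is a product
$R=R^1\times\cdots\times R^m$ of axis-parallel cubes, with side lengths
$\ell(R^i)$. A \emph{basis} is a nonempty translation-invariant family $\cR$ of
rectangles, and $M_\cR f(x)$ is the supremum of the averages of $|f|$ over the
members of $\cR$ that contain $x$. We study the estimates
\begin{equation}\label{eq:weak}
 |\{M_\cR f>\lambda\}|\leq C\int_{\R^d}\Phi\Bigl(\frac{|f|}\lambda\Bigr),
 \qquad\lambda>0.
\end{equation}
For $\Phi(t)=t[\log(e+t)]^\alpha$ this is the weak $L(\log L)^\alpha$ estimate.
We say that the power $\alpha$ \emph{cannot be improved} if \eqref{eq:weak} fails
for every nondecreasing $\Phi\colon[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and
$\Phi(t)=o(t(\log t)^\alpha)$ as $t\to\infty$.

The basis of all rectangles has $\alpha=m-1$. Zygmund expected $\alpha=k-1$
whenever the side lengths are nondecreasing functions of $k$ parameters. In this
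generality the prediction is false, by examples of Soria~\cite{Soria} and
Rey~\cite{ReyCounter}. It is true for the side lengths
\begin{equation}\label{eq:graph}
 (s_1,\ldots,s_{m-1},\phi(s_1,\ldots,s_{m-1})),\qquad
 \phi\text{ nondecreasing in each variable}.
\end{equation}
C\'ordoba~\cite{Cordoba} showed this in $\R^3$, and
Martikainen~\cite[Theorem~6.1]{Martikainen} recently did so for all $m\geq3$.
Martikainen bounds the $L^p$ norm of the maximal operator of an incomparable
dyadic family by a multiple of $(p')^{m-1}$. This settles a conjecture of
Rey~\cite{Rey} on the overlap of sparse families, and a strengthening of Rey's
slicing argument then gives the endpoint estimate. Related covering lemmas and
lower bounds can be found in \cite{FeffermanPipher,HOS,HS,Stokolos88,Stokolos06}.

Our main estimate requires no relation between the side lengths. Put
\[
 n(R)=\bigl(\lfloor-\log_2\ell(R^i)\rfloor\bigr)_{i=1}^m,\qquad
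 \Gamma=\{n(R):R\in\cR\}\subset\Z^m.
\]
Up to sign, $\Gamma$ is the \emph{spectrum} of $\cR$ in the sense of~\cite{HOS}.
Let $[N]=\{1,\ldots,N\}$. An \emph{$N$-division} is a map
$u(n)=(u_1(n_1),\ldots,u_m(n_m))$ in which every $u_i\colon\Z\to[N]$ is
nondecreasing. It cuts each axis of scales into at most $N$ intervals, and we call
$u(n)$ the \emph{cell} of $n$. Define
\begin{equation}\label{eq:profiles}
 D_\Gamma(N)=\max_u\#u(\Gamma),\qquad
 W_\Gamma(N)=\max_u\operatorname{width}u(\Gamma).
\end{equation}
The maxima are over all $N$-divisions, and the width is the largest size of an
antichain in the coordinatewise order. Non-integer arguments are rounded up. In
Theorem~\ref{thm:main} we prove that every basis satisfies
\begin{equation}\label{eq:main}
 |\{M_\cR f>\lambda\}|\leq C_{m,d}\int_{\R^d}\frac{|f|}\lambda\,
 W_\Gamma\Bigl(\log\Bigl(e+\frac{|f|}\lambda\Bigr)\Bigr),\qquad\lambda>0.
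\end{equation}
For \eqref{eq:graph} one has $W_\Gamma(N)\leq C_mN^{m-2}$, so Martikainen's
theorem is included. Monotonicity enters only by forbidding one order pattern
among incomparable shapes. Corollary~\ref{cor:pattern} shows that forbidding any
other pattern, of any length, gives the same conclusion.

The other function in \eqref{eq:profiles} determines the $L^p$ norm. Say that
$\Gamma$ contains a \emph{$(j,L)$-grid} if, for some $L$-division $u$, the
projection of $u(\Gamma)$ to some $j$ coordinates is all of $[L]^j$. The
\emph{rank} $\kappa$ of $\cR$ is the largest $j$ such that $\Gamma$ contains a
$(j,L)$-grid for every $L$. Theorem~\ref{thm:norm} gives
\begin{equation}\label{eq:norm}
 \|M_\cR\|_{L^p\to L^p}\approx D_\Gamma(p')\approx(p')^\kappa,\qquad1<p\leq2.
\end{equation}
The upper bound also holds for dyadic families without any invariance. In that
form it extends the maximal and overlap theorems
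\cite[Theorems~3.1, 3.2 and~6.2]{Martikainen} to all forbidden patterns and all
ranks, with constants independent of the dimensions $d_i$.

In the plane, Stokolos~\cite{Stokolos88} proved that the sharp weak type of a
basis is either $L^1$ or $L\log L$. Hagelstein and
Stokolos~\cite[Conjecture~1]{HS} conjectured that in every dimension it is
$L(\log L)^\alpha$ for an integer $\alpha$; see also~\cite{HOS}. By
\eqref{eq:norm}, the analogous statement for $L^p$ norms is true. The conjecture
itself is false in every dimension $d\geq3$. In Theorem~\ref{thm:hexagon} we
exhibit a basis for which \eqref{eq:main} gives the power
$\log_36=1.63\ldots$, and this power cannot be improved.

We also return to Zygmund's prediction with several dependent side lengths, as in
$(s,t,st,st^2)$. Theorem~\ref{thm:monomial} proves it for all nonconstant
nondecreasing monomials, up to a factor $C^{\log^*t}$ in $\Phi(t)$. Here $\log^*t$
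is the number of times the logarithm must be applied to $t$ to reach a value at
most $1$. These bases are generated by dilation groups of the kind studied by
Ricci and Stein~\cite{RicciStein}. We have not been able to remove the extra
factor, and we do not claim that \eqref{eq:main} is optimal for every basis.

\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lll@{}}
\hline
Side lengths & Weak-type power & Reference\\
\hline
One monotone relation & $m-2$ & \cite{Cordoba,Martikainen}\\
One pattern forbidden & $m-2$ & Corollary~\ref{cor:pattern}\\
Monomials in $k$ parameters & $k-1$, up to $C^{\log^*}$ & Theorem~\ref{thm:monomial}\\
A self-similar set, $m=3$ & exactly $\log_36$ & Theorem~\ref{thm:hexagon}\\
\hline
\end{tabular}
\end{center}

\subsection*{How the proofs work}

We use neither square functions nor slicing. Given $f\geq0$ and a point $x$, we
average $1+f$ in the $i$th variable only, and cut the $i$th axis of scales each
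time this average doubles or halves. This produces a division $u^x$ with about
$\log(e+f(x))$ intervals on each axis.

Suppose that two rectangles through $x$ have comparable cells. Their intersection
then has the same cell as one of them, say $R$. Passing from $R$ to the
intersection changes none of the one-variable averages by much, and one hopes that
it does not increase the full average by much either. Lemma~\ref{lem:good} proves
this in an integrated form, after half of the mass of $f$ on $R$ has been
discarded. The $L^2$ bound for the strong maximal operator now controls the total
contribution of all such pairs; Rey~\cite{Rey} also uses this bound to control
pairwise overlaps. By Dilworth's theorem the cells split into few chains, and
Cauchy--Schwarz over these chains gives \eqref{eq:main}. Using equal cells in
place of comparable ones gives the upper bound in \eqref{eq:norm}.

For monomials we label the rectangles through $x$ differently, by recording how
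$\log(1+f(x))$ is shared among the $m$ variables as a rectangle shrinks to $x$.
Up to a small error, $k-1$ linear functions of a label determine all of it. This
lets us replace a function bounded by $e^N$ with one bounded by a power of $N$,
and we iterate.

\subsection*{Notation and conventions}

We fix a product $\cD$ of $m$ dyadic grids of cubes. A cube of side length
$2^{-t}$ has \emph{generation} $t$, and $E^i_t$ averages in the $i$th variable over
the cubes of generation $t$. Intersecting $I,J\in\cD$ satisfy
$n(I\cap J)=n(I)\vee n(J)$, where $\vee$ is the coordinatewise maximum. Adding a
number to a vector means adding it to each coordinate. We write $\av fR$ for the
average of $f$ over $R$, and $p'=p/(p-1)$. Unless something else is said, implicit
constants depend on $m$ and $d$.

For a nonempty $\cG\subset\cD$, put
\[
 \Gamma_x=\{n(I):x\in I\in\cG\},\qquad
 D_\cG=\sup_xD_{\Gamma_x},\qquad W_\cG=\sup_xW_{\Gamma_x}.
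\]
Its overlap function is $h_\cG=\sum_{I\in\cG}\1_I$, and its shadow $\sh(\cG)$ is
the union of its members. It is \emph{$\eta$-sparse} if its members $I$ have
pairwise disjoint subsets of measure at least $\eta|I|$. Doob's inequality in each
variable gives $\|M_\cD f\|_p\leq(p')^m\|f\|_p$. By duality, if the sets
$A_I\subset I$ are pairwise disjoint and $b_I\geq0$, then
\begin{equation}\label{eq:dual}
 \Bigl\|\sum_Ib_I\frac{|A_I|}{|I|}\1_I\Bigr\|_q
 \leq q^m\Bigl(\sum_Ib_I^q|A_I|\Bigr)^{1/q},\qquad1<q<\infty.
\end{equation}

\section{A counting estimate for cells}\label{sec:counting}

Let $\Theta$ be any of $D_\Gamma,W_\Gamma,D_\cG,W_\cG$. It is nondecreasing and
$\Theta(1)=1$. On each of the $L^m$ residue classes modulo $L$ in $[LN]^m$, the
map $a\mapsto(\lceil a_i/L\rceil)_i$ is an order embedding into $[N]^m$. Hence
$\Theta(LN)\leq L^m\Theta(N)$, and so
\begin{equation}\label{eq:doubling}
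 \Theta(t)\leq\lceil t/s\rceil^m\,\Theta(s),\qquad s,t\geq1.
\end{equation}

The next lemma shows that $D_\Gamma$ always grows like an integer power. The case
$j=m-1$ is due to Marcus and Tardos~\cite{MarcusTardos} for $m=2$, and to Klazar
and Marcus~\cite{KlazarMarcus} in general. We adapt their argument.

\begin{lemma}[Sets without grids]\label{lem:grid}
Let $0\leq j\leq m$. If $\Gamma\subset\Z^m$ contains no $(j+1,L)$-grid, then
$D_\Gamma(N)\leq C_{m,L}N^j$ for all $N\geq1$.
\end{lemma}

\begin{proof}
The hypothesis passes from $\Gamma$ to its image under a division. Let $F_j(N)$ be
the largest size of a subset of $[N]^m$ without a $(j+1,L)$-grid. We show by
induction on $j$ that $F_j(N)\leq C_jN^j$. If $j=0$, each coordinate takes fewer
than $L$ values, so $C_0=L^m$ works.

Let $j\geq1$, and fix an integer $t\geq2C_{j-1}$. Take $S\subset[tN]^m$ without a
$(j+1,L)$-grid, and split $[tN]^m$ into $N^m$ boxes of side $t$. At most $F_j(N)$
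boxes meet $S$. Call a box \emph{heavy} if its part of $S$ contains a
$(j,L)$-grid. Every other box has at most $C_{j-1}t^{j-1}\leq t^j/2$ points of
$S$.

For each heavy box, choose a set $A$ of $j$ coordinates and an $L$-division $u$
that exhibit its grid. The \emph{type} of the box consists of $A$, the sides of the
box in the coordinates $i\in A$, and the restrictions of the corresponding $u_i$ to
these sides. There are at most $2^mN^jL^{tj}$ types. If the boxes of one type had
$L$ different sides in a coordinate $i\notin A$, then numbering these sides in
increasing order would give a $(j+1,L)$-grid in the coordinates $A\cup\{i\}$. So
each type has at most $L^m$ boxes, and
\[
 F_j(tN)\leq\tfrac12t^jF_j(N)+(2tL)^mL^{tj}N^j.
\]
It follows that $t^{-nj}F_j(t^n)$ is bounded in $n$. As $F_j$ is nondecreasing,
the induction is complete.
\end{proof}

A \emph{pattern of length $L$ in $j$ coordinates} is a tuple
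$(\pi_1,\ldots,\pi_j)$ of permutations of $[L]$. Rectangles $R_1,\ldots,R_L$
\emph{form} the pattern if
\[
 \ell(R_a^i)>\ell(R_b^i)\quad\text{whenever }i\leq j\text{ and }\pi_i(a)<\pi_i(b).
\]
A $(j,L)$-grid in the first $j$ coordinates produces every such pattern: choose
$R_a$ so that the first $j$ coordinates of its cell are
$\pi_1(a),\ldots,\pi_j(a)$.

\section{Maximal and overlap estimates for dyadic families}\label{sec:dyadic}

This section states the dyadic results and derives them from one finite estimate,
Lemma~\ref{lem:finite}, whose proof occupies Section~\ref{sec:stopping}.

\subsection{The endpoint estimates}

\begin{theorem}[Dyadic endpoint estimates]\label{thm:dyadic}
For every nonempty $\cG\subset\cD$ and every $\lambda>0$,
\begin{align}
 |\{M_\cG f>\lambda\}|&\leq C_m\int\frac{|f|}\lambda\,
 W_\cG\Bigl(\log\Bigl(e+\frac{|f|}\lambda\Bigr)\Bigr),\label{eq:dyadic-weak}\\
 \int_{\{M_\cG f>\lambda\}}M_\cG f&\leq C_m\int|f|\,
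 D_\cG\Bigl(\log\Bigl(e+\frac{|f|}\lambda\Bigr)\Bigr).\label{eq:dyadic-strong}
\end{align}
\end{theorem}

\begin{proof}
We may take $\lambda=1$ and $f\geq0$. Passing to a subfamily does not increase
$D_\cG$ or $W_\cG$. By monotone convergence we may therefore assume that $\cG$ is
finite and $f$ is bounded. Choose $t_0$ below all generations that occur in $\cG$.
Both sides are additive over the cubes $I_0\in\cD$ of generation $t_0$, so we may
assume that $\cG$ and $f$ live in one such cube.

Apply Lemma~\ref{lem:finite} to $f_T=E^1_T\cdots E^m_Tf$. For large $T$ we have
$M_\cG f_T=M_\cG f$. As $T\to\infty$, the functions $f_T$ converge to $f$ boundedly
and almost everywhere. By \eqref{eq:doubling}, the upper limit of each right side
for $f_T$ is at most $2^m$ times the right side for $f$.
\end{proof}

\subsection{Norm growth and overlap}

\begin{theorem}[Dyadic maximal estimate]\label{thm:lp}
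For every nonempty $\cG\subset\cD$,
\[
 \|M_\cG f\|_p\leq C_mD_\cG(p')\|f\|_p,\qquad1<p\leq2.
\]
\end{theorem}

\begin{proof}
Let $f\geq0$ and $f^\lambda=f\1_{\{f>\lambda\}}$. Where $M_\cG f>2\lambda$, we have
$M_\cG f^\lambda>\lambda$ and $M_\cG f\leq2M_\cG f^\lambda$. Thus
\eqref{eq:dyadic-strong} gives
\[
 \int_{\{M_\cG f>2\lambda\}}M_\cG f
 \leq C_m\int_{\{f>\lambda\}}f\,D_\cG(\log(e+f/\lambda)).
\]
Integrate against $(p-1)\lambda^{p-2}\ud\lambda$, and substitute
$\lambda=f(x)e^{-v}$ on the right:
\[
 2^{1-p}\|M_\cG f\|_p^p
 \leq C_m\|f\|_p^p\int_0^\infty(p-1)e^{-(p-1)v}D_\cG(2+v)\ud v.
\]
By \eqref{eq:doubling}, $D_\cG(2+v)\leq(2+(p-1)v)^mD_\cG(p')$. The last integral is
therefore at most $C_mD_\cG(p')$. Since $D_\cG\geq1$, taking $p$th roots finishes
the proof.
\end{proof}

\begin{corollary}[Families without grids]\label{cor:overlap}
Let $1\leq j\leq m$, and suppose that no $\Gamma_x$ contains a $(j+1,L)$-grid. Then
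$\|M_\cG f\|_p\leq C_{m,L}(p')^j\|f\|_p$ for $1<p\leq2$. If in addition $\cG$ is
$\eta$-sparse and $|\sh(\cG)|<\infty$, then
\[
 \int_{\sh(\cG)}\exp\bigl(c_{m,L}(\eta h_\cG)^{1/j}\bigr)\leq2|\sh(\cG)|.
\]
For $m\geq2$, the hypothesis holds with $j=m-1$ if some pattern of length $L$ in
$m$ coordinates is never formed by members of $\cG$ with a common point.
\end{corollary}

\begin{proof}
The maximal estimate follows from Theorem~\ref{thm:lp} and Lemma~\ref{lem:grid}.
For the overlap we use duality, as in~\cite{Martikainen}. Sparseness gives
$\eta\int h_\cG\varphi\leq\int_{\sh(\cG)}M_\cG\varphi$ for $\varphi\geq0$. Hence
$\|\eta h_\cG\|_q\leq C_{m,L}q^j|\sh(\cG)|^{1/q}$ for $q\geq2$. Taking $q=2n$ and
using H\"older's inequality, we get
$\int(\eta h_\cG)^{n/j}\leq(C_{m,L}n)^n|\sh(\cG)|$ for $n\geq1$. Now sum the
exponential series. The last assertion was observed at the end of
Section~\ref{sec:counting}.
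\end{proof}

The hypothesis of \cite[Theorem~6.2]{Martikainen}, which includes incomparability,
forbids the pattern with $L=2$ and all $\pi_i$ equal to the identity.

\section{Stopping times and the finite estimate}\label{sec:stopping}

In this section $I_0\in\cD$ is a cube of generation $t_0$, and $T\geq t_0$. All
rectangles are dyadic, lie in $I_0$, and have generations between $t_0$ and $T$.
The function $f\geq0$ is defined on $I_0$ and is constant on the cubes of
generation $T$. We put $g=1+f$, and integrals are over $I_0$.

\subsection{The division attached to a point}

Fix $i$. When the other variables are frozen, $(E^i_tg)_t$ is a martingale in
$x_i$. Let $\tau_1=t_0$, and let $\tau_{j+1}$ be the first $t\in(\tau_j,T]$ with
$E^i_tg/E^i_{\tau_j}g\notin[\frac12,2]$. It is $\infty$ if there is no such $t$.
Set
\[
 u^x_i(t)=1+\#\{j\geq2:\tau_j(x)\leq t\},\qquad N(x)=\max_iu^x_i(T).
\]
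Then $u^x$ is an $N(x)$-division, and for $t_0\leq s,t\leq T$,
\begin{equation}\label{eq:block}
 u^x_i(s)=u^x_i(t)\quad\Longrightarrow\quad E^i_tg(x)\leq4E^i_sg(x).
\end{equation}

\begin{lemma}[The number of intervals]\label{lem:number}
If $\Theta$ is $D_\cG$ or $W_\cG$, then
$\int f\,\Theta(N)\leq C_m\int f\,\Theta(\log(e+f))$.
\end{lemma}

\begin{proof}
Fix $i$, and put $Y_j=E^i_{\min(\tau_j,T)}g\geq1$. With $\rho=3/\sqrt8>1$, we have
$\rho\sqrt y\leq(1+y)/2$ for positive $y\notin[\frac12,2]$. Apply this to
$y=Y_{j+1}/Y_j$. Optional stopping gives
\[
 \rho\int_{\{\tau_{j+1}<\infty\}}Y_{j+1}^{1/2}
 \leq\int_{\{\tau_j<\infty\}}Y_j^{1/2}\,\frac{1+Y_{j+1}/Y_j}2
 =\int_{\{\tau_j<\infty\}}Y_j^{1/2}.
\]
If $\tau_2<\infty$, then $\max(Y_1,Y_2)>2$, and so
$Y_2^{1/2}\leq2(Y_1-1)+2(Y_2-1)$. The right side is nonnegative everywhere and has
integral $4\int f$. Summing over $i$, we obtain
\[
 |\{N\geq j\}|\leq4m\rho^{2-j}\int f,\qquad j\geq2.
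\]
Where $N=1$ or $f\geq\rho^{N/2}$, we have $N\leq C\log(e+f)$, and
\eqref{eq:doubling} applies. The remaining points contribute at most
$\sum_{j\geq2}j^m\rho^{j/2}|\{N=j\}|\leq C_m\int f$.
\end{proof}

\subsection{From one-variable averages to full averages}

The following lemma is the main step. It is important that the set $G_R$ does not
depend on $Q$.

\begin{lemma}[Subrectangles in the same cell]\label{lem:good}
Every rectangle $R$ with $\av fR>1$ has a subset $G_R$ such that
$\int_{G_R}f\geq\frac12\int_Rf$ and, for every rectangle $Q\subset R$,
\begin{equation}\label{eq:good}
 \int_{\{x\in Q\cap G_R\,:\,u^x(n(Q))=u^x(n(R))\}}f\leq2(16m)^m\av fR|Q|.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=n(R)$ and $\Lambda=16m$. Define $g_0=g$ and $g_i=E^i_{r_i}g_{i-1}$. On $R$,
the function $g_i$ is independent of $x_1,\ldots,x_i$, and $g_m=\av gR\leq2\av fR$.
For $x\in R$, let $\sigma_i(x)$ be the first $t\in[r_i,T]$ with
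\[
 E^i_tg_{i-1}(x)>\Lambda g_i(x),
\]
and let $U_i\subset R$ be the set where such a $t$ exists. Then $\sigma_i$ is a
stopping time in the variable $x_i$, and it does not depend on
$x_1,\ldots,x_{i-1}$. Put
\[
 B_i=\{x\in U_i:E^i_{\sigma_i}g(x)\leq4E^i_{r_i}g(x)\},\qquad
 G_R=R\setminus(B_1\cup\cdots\cup B_m).
\]
With the other variables frozen, $B_i$ and $U_i$ are unions of stopping cubes of
$\sigma_i$. Therefore
\[
 \int_{B_i}g=\int_{B_i}E^i_{\sigma_i}g\leq4\int_{U_i}E^i_{r_i}g
 =4\int_{U_i}g_i\leq\frac4\Lambda\int_{U_i}E^i_{\sigma_i}g_{i-1}
 \leq\frac4\Lambda\int_Rg.
\]
For the equality in the middle we averaged in $x_1,\ldots,x_{i-1}$, on which $U_i$
does not depend. Since $\int_Rg\leq2\int_Rf$, we have
$\int_{R\setminus G_R}f\leq\frac12\int_Rf$.

Let $q=n(Q)$, and let $\chi_i$ be the indicator of
$\{E^i_{q_i}g_{i-1}\leq\Lambda g_i\}$. Take $x$ in the domain of integration of
\eqref{eq:good}. If $\chi_i(x)=0$, then $r_i\leq\sigma_i(x)\leq q_i$. The function
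$u^x_i$ is constant on $[r_i,q_i]$, so \eqref{eq:block} gives $x\in B_i$, which is
excluded. Thus the left side of \eqref{eq:good} is at most
$\int_Qg_0\chi_1\cdots\chi_m$.

On $Q$, none of $\chi_i,\ldots,\chi_m$ depends on $x_i$. Hence
\[
 \int_Qg_{i-1}\chi_i\cdots\chi_m=\int_Q(E^i_{q_i}g_{i-1})\chi_i\cdots\chi_m
 \leq\Lambda\int_Qg_i\chi_{i+1}\cdots\chi_m.
\]
After $m$ steps we arrive at $\Lambda^m\av gR|Q|$.
\end{proof}

\subsection{The finite estimate}

\begin{lemma}[Finite endpoint estimates]\label{lem:finite}
In the setting of this section, \eqref{eq:dyadic-weak} and
\eqref{eq:dyadic-strong} hold with $\lambda=1$.
\end{lemma}

\begin{proof}
All sums below run over the members of $\cG$ on which the average of $f$ exceeds
$1$. Partition $\Omega=\{M_\cG f>1\}$ into sets $A_R\subset R$ with
$M_\cG f=\av fR$ on $A_R$, and put $\theta_R=|A_R|/|R|$. Abbreviate $u^x(n(R))$ to
$u^x(R)$. Divisions preserve $\vee$, so $u^x(R')\leq u^x(R)$ implies
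$u^x(R\cap R')=u^x(R)$. Lemma~\ref{lem:good} therefore gives
\begin{equation}\label{eq:pair}
 \int_{\{x\in G_R\cap G_{R'}\,:\,u^x(R')\leq u^x(R)\}}f\leq C_m\av fR|R\cap R'|.
\end{equation}

For \eqref{eq:dyadic-weak}, put $c_R=\theta_R/\av fR$ and $H=\sum c_R\1_{G_R}$.
Then $|\Omega|=\sum c_R\int_Rf\leq2\int fH$. By Dilworth's
theorem~\cite{Dilworth}, a finite ordered set of width $w$ splits into $w$ chains.
Thus $u^x(\Gamma_x)$ splits into at most $W_\cG(N(x))$ chains. Cauchy--Schwarz over
these chains gives $H^2\leq W_\cG(N)P$, where
\[
 P(x)=\sum_{R,R'\,:\,u^x(R),\,u^x(R')\text{ comparable}}
 c_Rc_{R'}\1_{G_R\cap G_{R'}}(x).
\]
By \eqref{eq:pair}, the inequality $c_{R'}\leq\theta_{R'}$, and \eqref{eq:dual},
\[
 \int fP\leq C_m\sum_{R,R'}\theta_R\theta_{R'}|R\cap R'|
 =C_m\Bigl\|\sum_R\theta_R\1_R\Bigr\|_2^2\leq C_m|\Omega|.
\]
Consequently,
\[
 |\Omega|^2\leq4\int f\,W_\cG(N)\int fP\leq C_m|\Omega|\int f\,W_\cG(N),
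\]
and Lemma~\ref{lem:number} proves \eqref{eq:dyadic-weak}.

For \eqref{eq:dyadic-strong}, take $c_R=\theta_R$, and define $P$ using only the
pairs with $u^x(R)=u^x(R')$. Now $S=\int_\Omega M_\cG f$ satisfies $S\leq2\int fH$,
and $H^2\leq D_\cG(N)P$. For equal cells, \eqref{eq:pair} can be used with $R$ and
$R'$ in either order. The geometric mean of the two bounds and \eqref{eq:dual} give
\[
 \int fP\leq C_m\Bigl\|\sum_R\theta_R\av fR^{1/2}\1_R\Bigr\|_2^2
 \leq C_m\sum_R\av fR|A_R|=C_mS.
\]
As before, $S\leq C_m\int f\,D_\cG(N)$, and we apply Lemma~\ref{lem:number}.
\end{proof}

\section{Estimates for arbitrary bases}\label{sec:bases}

Let $\cR$ be a basis with spectrum $\Gamma$. By translation invariance the sets
$\{M_\cR f>\lambda\}$ are open. Put $\cD_\Gamma=\{I\in\cD:n(I)\in\Gamma\}$.

\subsection{The endpoint estimate}

\begin{theorem}[Endpoint estimate for every basis]\label{thm:main}
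Every basis satisfies \eqref{eq:main}, with a constant that is independent of the
basis.
\end{theorem}

\begin{proof}
We use the shifted dyadic grids in the form given in
\cite[Lemma~6.3]{Martikainen}. There are $3^d$ product grids $\cD^\tau$ such that
every rectangle $R$ lies in a member $I$ of one of them with $n(I)=n(R)-2$. Since
$|I|\leq8^d|R|$,
\begin{equation}\label{eq:cover}
 M_\cR f\leq8^d\max_\tau M_{\cD^\tau_{\Gamma-2}}f.
\end{equation}
Translating $\Gamma$ changes neither $D_\Gamma$ nor $W_\Gamma$. Apply
\eqref{eq:dyadic-weak} in each grid, and absorb the factor $8^d$ by
\eqref{eq:doubling}.
\end{proof}

\begin{corollary}[The Zygmund estimate under a forbidden pattern]\label{cor:pattern}
Let $m\geq2$. Suppose that some pattern of length $L$ in $m-1$ coordinates is never
formed by members of $\cR$ whose side-length vectors in $\R^m$ are pairwise
incomparable. Then $M_\cR$ satisfies the weak $L(\log L)^{m-2}$ estimate with a
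constant $C_{m,d,L}$.
\end{corollary}

\begin{proof}
Let $u$ be an $N$-division and $S\subset u(\Gamma)$ an antichain. The projection of
$S$ to the first $m-1$ coordinates is injective. If its image contained an
$(m-1,L)$-grid, some rectangles with distinct cells in $S$ would form the pattern.
Their side-length vectors would be pairwise incomparable, because their cells are.
Lemma~\ref{lem:grid} therefore gives $\#S\leq C_{m,L}N^{m-2}$, and
Theorem~\ref{thm:main} applies.
\end{proof}

The bases \eqref{eq:graph} satisfy the hypothesis with $L=2$ and all $\pi_i$ equal
to the identity. This recovers \cite[Theorem~6.1]{Martikainen}, uniformly in
$\phi$.

\subsection{Lower bounds and the exact norm growth}

The test functions below are Stokolos's crystals~\cite{Stokolos88,Stokolos06}.
Part (b) of the lemma is essentially \cite[Lemma~3]{HOS}.

\begin{lemma}[Test functions]\label{lem:test}
Let $T_1,\ldots,T_m\subset\Z$ each have fewer than $N$ elements, and put
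$v(n)=(\#\{t\in T_i:t\leq n_i\})_{i=1}^m$.
\begin{enumerate}
\item[(a)] For $1<p\leq2$, we have
$\|M_\cR\|_{L^p\to L^p}\gtrsim2^{-mN/p'}\#v(\Gamma)$.
\item[(b)] Let $\alpha,c>0$. Suppose that, for arbitrarily large $N$, the sets $T_i$
can be chosen so that at least $cN^\alpha$ points of $v(\Gamma)$ have the same
coordinate sum. Then the power $\alpha$ cannot be improved.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to null sets, each $I\in\cD_\Gamma$ is a union of $2^d$ members of $\cR$, each of
measure at least $2^{-d}|I|$. If $\av{|f|}I>\lambda$, one of them lies in
$U=\{M_\cR f>2^{-d}\lambda\}$, and so $I\subset\{M_\cD\1_U\geq2^{-d}\}$. The $L^2$
bound for $M_\cD$ gives
\begin{equation}\label{eq:reverse}
 |\{M_{\cD_\Gamma}f>\lambda\}|\leq4^{m+d}|\{M_\cR f>2^{-d}\lambda\}|.
\end{equation}

Choose a finite $\Gamma'\subset\Gamma$ with $v(\Gamma')=v(\Gamma)$. Take a cube
$I_0\in\cD$ whose generation is below all the integers occurring in $\Gamma'$ and
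in the $T_i$. Let $r_{i,t}(x_i)$ equal $1$ on half of the children of each cube of
generation $t-1$, and $-1$ on the other half. Put
\[
 f=\1_{I_0}\prod_{i=1}^m\prod_{t\in T_i}(1+r_{i,t}).
\]
Then $\int f=|I_0|$, and $f=2^{\#T_1+\cdots+\#T_m}\1_E$ for a set $E$. Averaging over
the rectangles $I$ with $n(I)=n\in\Gamma'$ deletes the factors with $t>n_i$.

For $a\in v(\Gamma)$, let $A_a\subset I_0$ be the set where, for every $i$, the
first $a_i$ of the functions $r_{i,t}$, $t\in T_i$, equal $1$ and the next one, if
there is one, equals $-1$. These sets are disjoint. With $|a|=a_1+\cdots+a_m$,
\[
 |A_a|\geq2^{-|a|-m}|I_0|,\qquad M_{\cD_\Gamma}f\geq2^{|a|}\text{ on }A_a.
\]
Thus $\int_{I_0}M_{\cD_\Gamma}f\geq2^{-m}\#v(\Gamma)|I_0|$, while
$\|f\|_p\leq2^{mN/p'}|I_0|^{1/p}$. H\"older's inequality and \eqref{eq:reverse}
prove (a).

For (b), let $l$ be the common sum and $\lambda=2^{l-d-1}$. Then $f/\lambda=b\1_E$
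with $2\leq b\leq2^{mN+d+1}$, and \eqref{eq:reverse} gives
$|\{M_\cR f>\lambda\}|\gtrsim cN^\alpha b|E|$. If \eqref{eq:weak} holds, then
$\Phi(b)/b$ is at least a fixed multiple of $N^\alpha$. This forces $b\to\infty$ as
$N\to\infty$, and it excludes $\Phi(b)=o(b(\log b)^\alpha)$.
\end{proof}

\begin{theorem}[Exact norm growth]\label{thm:norm}
Every basis satisfies \eqref{eq:norm}, where $\kappa$ is its rank. The constants in
the first comparison depend on $m$ and $d$, and those in the second depend on the
basis. The weak $L(\log L)^\kappa$ estimate holds, and if $\kappa\geq2$ the power
$\kappa-1$ cannot be improved.
\end{theorem}

\begin{proof}
The upper bound by $D_\Gamma(p')$ follows from \eqref{eq:cover} and
Theorem~\ref{thm:lp}. Let $u$ attain $D_\Gamma(N)$, and put
$T_i=\{t:u_i(t)>u_i(t-1)\}$. Then $\#v(\Gamma)=D_\Gamma(N)$, so
Lemma~\ref{lem:test}(a) with $N=\lceil p'\rceil$ gives the lower bound. The
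definition of the rank and Lemma~\ref{lem:grid} give
$N^\kappa\leq D_\Gamma(N)\leq C_\Gamma N^\kappa$.

The weak-type estimate follows from $W_\Gamma\leq D_\Gamma$. Finally, the
coordinate sum takes at most $mN$ values on $v(\Gamma)$, so
Lemma~\ref{lem:test}(b) applies with $\alpha=\kappa-1$.
\end{proof}

\section{Several dependent side lengths}\label{sec:monomial}

Let $\gamma=(\gamma_{ij})$ be a real $m\times k$ matrix whose row sums $w_i$ are
positive. Let $\cR_\gamma$ be the basis of all rectangles with
\[
 \ell(R^i)=s_1^{\gamma_{i1}}\cdots s_k^{\gamma_{ik}}\quad(1\leq i\leq m),
 \qquad s_1,\ldots,s_k>0.
\]
In this section constants may depend on $\gamma$ and $d$.

\begin{theorem}[Monomial side lengths]\label{thm:monomial}
For every $\lambda>0$,
\begin{equation}\label{eq:monomial}
 |\{M_{\cR_\gamma}f>\lambda\}|\leq C\int\frac{|f|}\lambda
 \Bigl[\log\Bigl(e+\frac{|f|}\lambda\Bigr)\Bigr]^{k-1}C^{\log^*(|f|/\lambda)}.
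\end{equation}
If the matrix $\gamma$ has rank $k\geq2$, then the power $k-1$ cannot be improved,
and $\|M_{\cR_\gamma}\|_{L^p\to L^p}\approx(p')^k$ for $1<p\leq2$.
\end{theorem}

Estimate \eqref{eq:monomial} extends to side lengths that are nonzero polynomials
in $s_1,\ldots,s_k$ with nonnegative coefficients and no constant term. Indeed,
each such polynomial is comparable to its largest monomial. After all the $s_j$ are
multiplied by a constant, every rectangle lies in one of comparable volume from one
of finitely many bases $\cR_\gamma$.

\subsection{Reduction to a recursion}

Let $V$ be the space of those $z\in\R^m$ for which $(w_iz_i)_i$ is in the range of
$\gamma$. It has dimension at most $k$ and contains $(1,\ldots,1)$. If
$\nu(z)=(\lfloor w_iz_i\rfloor-2)_i$, then $\Gamma-2=\nu(V)$. By \eqref{eq:cover},
it suffices to prove \eqref{eq:monomial} for $M=M_{\cD_{\nu(V)}}$.

For $N\geq1$, let $B(N)$ be the least constant such that
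\[
 |\{Mf>1\}|\leq B(N)\int f\qquad\text{whenever }0\leq f\leq e^N.
\]
The $L^2$ bound and the example $f=2\cdot\1_I$ show that
$\frac12\leq B(N)\leq4^me^N$.

\begin{lemma}[The recursion]\label{lem:recursion}
There is $C_0\geq3$ such that, for $N\geq3$, $s=\log N$ and $0\leq f\leq e^N$,
\begin{equation}\label{eq:recursion}
 |\{Mf>1\}|\leq C\,B(C_0s)\int f\Bigl(1+\frac{\log(1+f)}s\Bigr)^{k-1}.
\end{equation}
\end{lemma}

We postpone the proof to the end of the section.

\begin{proof}[Proof of Theorem~\ref{thm:monomial}]
Put $b(N)=N^{1-k}B(N)$. The lemma gives $b(N)\leq Cb(C_0\log N)$ for $N\geq3$. For
large $N$, two applications of the map $N\mapsto C_0\log N$ lead to a number
between $3$ and $\log N$. Hence $b(N)\leq C^{\log^*N}$ for $N\geq3$. Inserting this
in \eqref{eq:recursion}, we get
\begin{equation}\label{eq:bounded}
 |\{Mf>1\}|\leq C^{\log^*N}\int f\,[\log N+\log(1+f)]^{k-1},
 \qquad0\leq f\leq e^N.
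\end{equation}

Now let $f\geq0$ be arbitrary. Put $y_0=3$ and $y_j=e^{y_{j-1}}$. Let $f_0$ be the
restriction of $f$ to $\{f\leq3\}$, and $f_j$ its restriction to
$\{y_{j-1}<f\leq y_j\}$. Then
\[
 \{Mf>1\}\subset\bigcup_{j\geq0}\{M(2^{j+1}f_j)>1\}.
\]
The set with $j=0$ has measure at most $2B(2)\int f_0$. For $j\geq1$, apply
\eqref{eq:bounded} with $N=2y_{j-1}$. This bounds the measure of the $j$th set by
$C^j\int f_j[\log(e+f_j)]^{k-1}$. Since $j\leq\log^*f$ where $f_j\neq0$, summation
proves \eqref{eq:monomial}.

Suppose that $\gamma$ has rank $k$. Then $\Gamma$ projects onto $\Z^k$ in some $k$
coordinates, so $\kappa\geq k$. An $N$-division cuts the range of $\gamma$ by fewer
than $mN$ hyperplanes, hence into $O(N^k)$ pieces. Thus $\kappa=k$, and
Theorem~\ref{thm:norm} gives the remaining assertions.
\end{proof}

\subsection{A factorization along dilations}

We take $I_0$, $t_0$, $T$, $f$ and $g=1+f$ as in Section~\ref{sec:stopping}, and
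write $\E$ for expectation with respect to normalized Lebesgue measure on $I_0$.
The factorization below is the one underlying directed information~\cite{Massey}.
Our use of it was suggested by the concavity arguments of parametric matroid
optimization~\cite{Eppstein}.

A \emph{digit} is a pair $\delta=(i,t)$ with $t_0<t\leq T$. Its value $x_\delta$
records which child of its cube of generation $t-1$ contains $x_i$. These values
are independent, and $g$ is a function of them. For $z\in\R^m$, the
\emph{$z$-time} of $(i,t)$ is $(t+2)/w_i-z_i$. Let $\cF_z$ be the $\sigma$-algebra
generated by the digits of nonpositive $z$-time. Its atoms are dyadic rectangles,
and a rectangle $R$ with $n(R)=\nu(z)$ is one of them.

Order the digits by $z$-time, breaking ties by $i$, and call this order $\prec_z$.
Put
\[
 \varphi_{z,\delta}=
 \frac{\E[g\mid x_{\delta'},\ \delta'\preceq_z\delta]}
      {\E[g\mid x_{\delta'},\ \delta'\prec_z\delta]}.
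\]
Let $a_i(z)$ be the product of $\varphi_{z,\delta}$ over the digits $\delta=(i,t)$
of positive $z$-time. For $P\subset[m]$, put $a_P(z)=\prod_{i\in P}a_i(z)$. The
full product telescopes:
\begin{equation}\label{eq:telescope}
 g=\E[g\mid\cF_z]\,a_1(z)\cdots a_m(z).
\end{equation}

\begin{lemma}[Mixing factors]\label{lem:mix}
Let $q,z^1,\ldots,z^m\in\R^m$ satisfy $z^i\leq q$ and $z^i_i=q_i$ for all $i$. Then
$\E[a_1(z^1)\cdots a_m(z^m)\mid\cF_q]=1$.
\end{lemma}

\begin{proof}
The product has one factor $\varphi_{z^i,\delta}$ for each digit $\delta=(i,t)$ of
positive $q$-time. The average of this factor in $x_\delta$ is $1$, and otherwise
it depends only on digits $\delta'\prec_{z^i}\delta$. Replacing $z^i$ by $q$
preserves the time of $\delta$ and increases no other time. Hence these digits also
satisfy $\delta'\prec_q\delta$. Now integrate out the digits of positive $q$-time,
from the last to the first in the order $\prec_q$.
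\end{proof}

Call $P\subset[m]$ \emph{leading} for $v\in\R^m$, with \emph{threshold} $\theta$,
if $v_i\geq\theta$ for $i\in P$ and $v_i\leq\theta$ for $i\notin P$. We write
$\zeta_P=\sum_{i\in P}\zeta_i$, and $\pi_V$ for the orthogonal projection onto $V$.

\begin{lemma}[A linear estimate]\label{lem:linear}
Let $v\in V$, $\zeta\in\R^m$ and $s>0$. If $|\pi_V\zeta|\leq s$, and
$\zeta_P\geq-s$ for every $P$ that is leading for $v$, then $|\zeta|\leq Cs$, with
$C$ independent of $v$.
\end{lemma}

\begin{proof}
The leading sets depend only on the order relations among the coordinates of $v$.
We may therefore take $v$ from a fixed finite subset of $V$. Let
$\theta_1>\cdots>\theta_r$ be the distinct coordinates of $v$, and put
$P_j=\{i:v_i\geq\theta_j\}$ and $P_0=\varnothing$. Then
\[
 \zeta\cdot v=\sum_{j<r}(\theta_j-\theta_{j+1})\zeta_{P_j}+\theta_r\zeta_{[m]}.
\]
Both $\zeta\cdot v$ and $\zeta_{[m]}$ are $O(s)$, since $v$ and $(1,\ldots,1)$ lie
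in $V$. As each $\zeta_{P_j}$ is at least $-s$, all of them are $O(s)$. If
$i\in P_j\setminus P_{j-1}$, then $P_{j-1}\cup\{i\}$ is leading, so
$\zeta_i\geq-s-\zeta_{P_{j-1}}\geq-Cs$. Together with $\zeta_{[m]}=O(s)$, this
proves the lemma.
\end{proof}

\subsection{Proof of the recursion}

\begin{proof}[Proof of Lemma~\ref{lem:recursion}]
Let $\Omega(f)$ be the union of the $R\in\cD_{\nu(V)}$ with $1<\av fR\leq2$. Then
$\{Mf>1\}=\bigcup_{j\geq0}\Omega(2^{-j}f)$, so it suffices to bound $|\Omega(f)|$
by the right side of \eqref{eq:recursion}. Every finite dyadic family has a
$\frac12$-sparse subfamily whose shadow is smaller in measure by a factor of at most
$4^{m+1}$; this is the C\'ordoba--Fefferman selection~\cite{CF}, see also
\cite[Lemma~6.4]{Martikainen}. We must therefore bound
\[
 S=\sum_{R\in\cG}|R|,
\]
where $\cG\subset\cD_{\nu(V)}$ is finite and $\frac12$-sparse, and $1<\av fR\leq2$
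for $R\in\cG$. As in the proof of Theorem~\ref{thm:dyadic}, we may work in the
finite setting above. We may also assume $\int f\leq S$, since $B\geq\frac12$.

Write $h=h_\cG$. By \eqref{eq:dual}, $\|h\|_q\leq2q^mS^{1/q}$ for $q>1$. For
$R\in\cG$, fix $z_R\in V$ with $\nu(z_R)=n(R)$. Define its \emph{label} at $x\in R$
by
\[
 \xi(R,x)=\bigl(\log a_i(z_R)(x)\bigr)_{i=1}^m.
\]
Since $2<\av gR\leq3$, \eqref{eq:telescope} gives
\begin{equation}\label{eq:sum}
 \log g(x)-\log3\leq\xi_{[m]}(R,x)\leq\log g(x)-\log2.
\end{equation}

\emph{Discarding a small part of the mass.}
For each triple $(R,R',P)$ such that $P$ is leading for $z_{R'}-z_R$ with some
nonnegative threshold, fix one such threshold $\theta(R,R',P)$. Let $\Lambda>1$,
and let $G_R$ be the set of $x\in R$ at which
\begin{align}
 a_P(z_R+\theta)&\leq\Lambda a_P(z_R)
 &&\text{for all $P$ and all $\theta\geq0$},\label{eq:first}\\
 a_P(z_{R'})&\leq\Lambda a_P(z_R+\theta(R,R',P))
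 &&\text{for all such triples with $x\in R'$}.\label{eq:second}
\end{align}

Under the measure $g\ud x$, the conditional density of $x_\delta$ given the
$\prec_z$-earlier digits is $\varphi_{z,\delta}$. Adding $\theta$ to $z$ does not
change the order $\prec_z$. Hence $a_P(z_R+\theta)/a_P(z_R)$, as a process in
$\theta\geq0$, is a positive martingale on $R$ for this measure, and it starts at
$1$. By the maximal inequality, \eqref{eq:first} fails on a set of $g\ud x$-measure
at most $3\cdot2^m|R|/\Lambda$.

For \eqref{eq:second}, put $z=z_{R'}$ and $y=z_R+\theta(R,R',P)$. The set
$R\cap R'$ belongs to $\cF_{y\vee z}$. By \eqref{eq:telescope} and
Lemma~\ref{lem:mix} with $q=y\vee z$,
\[
 \int_{R\cap R'}g\,\frac{a_P(z)}{a_P(y)}
 =\int_{R\cap R'}\E[g\mid\cF_y]\,a_P(z)a_{P^c}(y)
 =\int_{R\cap R'}\E[g\mid\cF_y]\leq\int_{R\cap R'}(1+M_\cD f).
\]
Chebyshev's inequality and summation over all triples now give
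\[
 \sum_{R\in\cG}\int_{R\setminus G_R}g
 \leq\frac{2^m}\Lambda\Bigl(3S+\int h^2(1+M_\cD f)\Bigr).
\]
Take $p$ with $p'=N$. From $f\leq e^N$ and $\int f\leq S$ we get
$\|f\|_p\leq eS^{1/p}$. Thus
\[
 \int h^2M_\cD f\leq\|h\|_{2N}^2N^m\|f\|_p\leq CN^{3m}S.
\]
We choose $\Lambda$ to be a large constant times $N^{3m}$. Then
$\log\Lambda\leq Cs$, and
\begin{equation}\label{eq:discard}
 \sum_{R\in\cG}\int_{R\setminus G_R}f\leq S/8.
\end{equation}

\emph{Grouping the rectangles.}
Let $x\in G_R\cap G_{R'}$ and $\zeta=\xi(R,x)-\xi(R',x)$, and let $P$ be leading for
$z_{R'}-z_R$. If $P$ has a nonnegative threshold, \eqref{eq:first} and
\eqref{eq:second} give $\zeta_P\geq-2\log\Lambda$. Otherwise $P^c$ is leading for
$z_R-z_{R'}$ with a positive threshold, and so $\zeta_{P^c}\leq2\log\Lambda$. Since
$|\zeta_{[m]}|\leq1$ by \eqref{eq:sum}, in both cases
\begin{equation}\label{eq:monotone}
 \zeta_P\geq-Cs.
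\end{equation}

Tile $V$ by cubes of side $s$ having one edge parallel to $(1,\ldots,1)$. For each
$x$, sort the rectangles $R$ with $x\in G_R$ into \emph{groups}, according to the
cube that contains $\pi_V\xi(R,x)$. Taking $\theta$ large in \eqref{eq:first} shows
that $\xi_i(R,x)\geq-\log\Lambda$. Thus $|\xi(R,x)|\leq C(s+\log g(x))$ by
\eqref{eq:sum}, which also confines the component along $(1,\ldots,1)$ to an
interval of length at most $1$. The number $J(x)$ of groups therefore satisfies
\begin{equation}\label{eq:groups}
 J(x)\leq C\bigl(1+s^{-1}\log g(x)\bigr)^{k-1}.
\end{equation}
By \eqref{eq:monotone} and Lemma~\ref{lem:linear}, the labels within one group
differ by at most $Cs$.

\emph{Spreading the mass.}
In each group and for each $i$, choose by a fixed rule a member $R_i$ that
maximizes the $i$th coordinate of $z_R$. Call $\mathbf R=(R_1,\ldots,R_m)$ the tuple
of the group. The rectangle $Q_{\mathbf R}=R_1\cap\cdots\cap R_m$ is an atom of
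$\cF_q$, where $q=z_{R_1}\vee\cdots\vee z_{R_m}$, and it lies in every member of the
group. Let $X_{\mathbf R}\subset Q_{\mathbf R}$ be the set of points at which
$\mathbf R$ is the tuple of some group. On this set,
\[
 f\leq3\prod_ia_i(z_{R_1})\leq e^{Cs}\prod_ia_i(z_{R_i}).
\]
Lemma~\ref{lem:mix} gives $\int_{X_{\mathbf R}}f\leq e^{Cs}|Q_{\mathbf R}|$. Summing
over the tuples that occur, define
\[
 F=\sum_{\mathbf R}\frac{\1_{Q_{\mathbf R}}}{|Q_{\mathbf R}|}\int_{X_{\mathbf R}}f.
\]
Then, for a constant $C_1$,
\[
 F\leq e^{C_1s}h^m,\qquad\int F=\int fJ,\qquad
 \int_RF\geq\int_{G_R}f\quad(R\in\cG).
\]
The last inequality holds because each point of $G_R$ lies in some $X_{\mathbf R}$
with $Q_{\mathbf R}\subset R$.

Put $F'=F\1_{\{h\leq H\}}$, where $H$ is a large constant times $e^{C_1s}$. Then
$2F'\leq e^{C_0s}$ for a suitable $C_0\geq3$, and
\[
 \sum_{R\in\cG}\int_R(F-F')\leq\frac{e^{C_1s}}H\int h^{m+2}\leq S/8.
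\]
Combining this with \eqref{eq:discard} and $|R|\leq\int_Rf$, we find
$\sum_R(|R|-\int_RF')_+\leq S/4$. Hence the measures of the rectangles with
$\av{F'}R>\frac12$ add up to at least $S/2$. By sparseness their union has measure
at least $S/4$. It follows that
\[
 S\leq4|\{M(2F')>1\}|\leq8B(C_0s)\int fJ,
\]
and \eqref{eq:groups} completes the proof.
\end{proof}

\section{A basis with a non-integer exponent}\label{sec:hexagon}

Let $m=3$, with arbitrary dimensions $d_i$. Let $\Sigma\subset\Z^3$ consist of the
six permutations of $(0,1,2)$, and put
\[
 H_n=\Bigl\{\sum_{j=1}^n3^{n-j}\sigma^j:\sigma^1,\ldots,\sigma^n\in\Sigma\Bigr\},
 \qquad\Gamma=\bigcup_{n\geq1}(H_n+3^n).
\]

\begin{theorem}[A non-integer sharp power]\label{thm:hexagon}
Let $\cR$ consist of all rectangles with side lengths
$(2^{-a_1},2^{-a_2},2^{-a_3})$, $a\in\Gamma$, and let $\alpha=\log_36$. Then
$M_\cR$ satisfies the weak $L(\log L)^\alpha$ estimate, and the power $\alpha$
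cannot be improved.
\end{theorem}

We need the permanent inequality of Bristiel and Caputo~\cite{BC}. A nonnegative
$n\times n$ matrix with rows $r_1,\ldots,r_n$ has permanent at most
$\max\{1,n!\,n^{-n/p}\}\prod_i\|r_i\|_{\ell^p}$, for every $p\geq1$. Put
$\beta=\alpha/3$, so that $\frac12<\beta<1$. The case $n=3$, $p=1/\beta$ says that
\begin{equation}\label{eq:permanent}
 \sum_{\sigma\in\Sigma}(b_{1\sigma_1}b_{2\sigma_2}b_{3\sigma_3})^\beta
 \leq\prod_{i=1}^3(b_{i0}+b_{i1}+b_{i2})^\beta,\qquad b_{ij}\geq0.
\end{equation}
If some $b_{ij}$ vanishes, \eqref{eq:permanent} also holds with $\frac12$ in place
of $\beta$. Indeed, for rows $x,y,z$ with $x_3=0$, two applications of
Cauchy--Schwarz bound the permanent by
\[
 z_3(x_1y_2+x_2y_1)+y_3(x_1z_2+x_2z_1)
 \leq|x|\bigl(z_3|(y_1,y_2)|+y_3|(z_1,z_2)|\bigr)\leq|x||y||z|.
\]

\begin{proof}[Proof of Theorem~\ref{thm:hexagon}]
\emph{The lower bound.}
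In Lemma~\ref{lem:test}, take $N=3^n$ and $T_i=\Z\cap(3^n,2\cdot3^n)$. Then
$v(\Gamma)$ contains $H_n$, whose $6^n=N^\alpha$ points all have the same coordinate
sum. So the power $\alpha$ cannot be improved.

\emph{Reduction to a count.}
By Theorem~\ref{thm:main}, it remains to show that $W_\Gamma(N)\lesssim N^\alpha$.
Take an antichain of cells of an $N$-division, and choose one point of $\Gamma$ in
each. Points from different sets $H_n+3^n$ are comparable, so all the chosen points
come from one of them. After a translation, we have a set $K\subset H_n$ and an
$N$-division $u$ such that the cells of any two points of $K$ differ in at least two
coordinates.

A \emph{node} is a box $Q=Q_1\times Q_2\times Q_3\subset\{0,\ldots,3^n-1\}^3$
obtained by prescribing the first few ternary digit vectors
$\sigma^1,\ldots,\sigma^j\in\Sigma$. If $j<n$, it has six children, which cover
$Q\cap H_n$. A \emph{cut} in coordinate $i$ is a pair of consecutive integers on
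which $u_i$ differs. Let $c_i(Q)$ be the number of cuts contained in $Q_i$, and put
\[
 \Pi(Q)=c_1(Q)c_2(Q)c_3(Q),\qquad K(Q)=\#(K\cap Q).
\]
Any two coordinates of its cell determine a point of $K$, so
\begin{equation}\label{eq:two}
 K(Q)\leq(c_i(Q)+1)(c_j(Q)+1),\qquad i\neq j.
\end{equation}
Call $Q$ \emph{full} if $\Pi(Q)>0$. A full node is \emph{idle} if one of its
children has the same three numbers $c_i$. With $A=34/(\beta-\frac12)\geq68$, we
claim that every full node satisfies
\begin{equation}\label{eq:claim}
 K(Q)\leq A\,\Pi(Q)^\beta-
 \begin{cases}12,&Q\text{ idle},\\24,&Q\text{ not idle}.\end{cases}
\end{equation}
For the root, \eqref{eq:claim} gives $\#K\leq AN^\alpha$ if it is full, and
\eqref{eq:two} gives $\#K\leq N$ if it is not. We prove the claim by induction on
the size of $Q$. Note that a full node has children.

\emph{Idle nodes.}
Descend through children with the same numbers $c_i$ until a node $Q'$ that is not
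idle is reached. Distinct members of $\Sigma$ differ in at least two coordinates.
Hence each $a\in K\cap(Q\setminus Q')$ has $a_i\notin Q_i'$ for at least two
indices $i$. All the cuts of $Q_i$ lie in $Q_i'$, so $u_i$ takes at most two values
on $Q_i\setminus Q_i'$. There are thus at most $3\cdot4$ such points, and
\eqref{eq:claim} for $Q$ follows from \eqref{eq:claim} for $Q'$.

\emph{The other full nodes.}
Write $c_i=c_i(Q)$ and $\Pi=\Pi(Q)$. We use \eqref{eq:permanent} with $b_{ij}$ equal
to the number of cuts in the $j$th third of $Q_i$. If all six children are full,
the induction hypothesis gives $K(Q)\leq A\Pi^\beta-72$. If $c_i\geq\Pi^{1/2}$ for
some $i$, then \eqref{eq:two} for the other two indices gives
$K(Q)\leq4\Pi^{1/2}\leq A\Pi^\beta-24$.

Assume from now on that $c_i<\Pi^{1/2}$ for all $i$, and that some child is not
full. If no child is full, \eqref{eq:two} allows at most $2\Pi^{1/2}$ points in
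each, so $K(Q)\leq12\Pi^{1/2}\leq A\Pi^\beta-24$. Otherwise, let $Q^*$ be a child
with the largest value of $\Pi(Q^*)$. It is full. Put
\[
 y=\bigl(\Pi(Q^*)/\Pi\bigr)^{1/2},\qquad l=\max_i\bigl(c_i-c_i(Q^*)\bigr).
\]
We have $l\geq1$, since $Q$ is not idle. For an index $i$ attaining the maximum,
$y\leq(1-l/c_i)^{1/2}\leq1-l/(2\Pi^{1/2})$. Some $b_{ij}$ vanishes, so
\eqref{eq:permanent} is available with the exponent $\frac12$. Summing over the
children $Q'$, and using concavity of $y^{2\beta-1}$, we get
\[
 \sum_{Q'}\Pi(Q')^\beta\leq y^{2\beta-1}\Pi^\beta
 \leq\bigl(1-(2\beta-1)(1-y)\bigr)\Pi^\beta
 \leq\Pi^\beta-(\beta-\tfrac12)l.
\]
Let $Q'$ be a child that is not full, say $c_i(Q')=0$. It differs from $Q^*$ in some
coordinate $j\neq i$, and then $c_j(Q')\leq l$. By \eqref{eq:two},
$K(Q')\leq l+1\leq2l$. There are at most five such children. Applying the induction
hypothesis to the others, we conclude that
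\[
 K(Q)\leq A\Pi^\beta-34l+10l\leq A\Pi^\beta-24.
\]
This proves \eqref{eq:claim} and the theorem.
\end{proof}

For this basis the weak $L(\log L)^j$ estimate fails for $j=0,1$, and it is not
optimal for $j\geq2$. Taking $d_1=d_2=1$ and $d_3=d-2$ therefore disproves
\cite[Conjecture~1]{HS} in $\R^d$ for every $d\geq3$.

\end{document}
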